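\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\OS}{\mathcal{O}_{K,S}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\tp}{\mathrm{top}}

\begin{document}

\title[Hypersurfaces with good reduction]{The dimension of the locus of hypersurfaces with good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

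\begin{abstract}
Fix a number field $K$ and an integer $m\geq 2$. We prove that the hypersurfaces of degree $d$ in $\PP^m_K$ with good reduction outside a finite set $S$ lie in a subvariety whose dimension is a vanishing proportion of the dimension of the parameter space as $d\to\infty$, uniformly in $S$. For prime $d$ we save a power of $d$. The same holds with $\PP^m$ replaced by any smooth projective variety of dimension $m$. Lawrence and Venkatesh proved that this subvariety is proper for large $m$ and $d$, and left open whether its codimension has to be large. Our proof has two parts: a non-density criterion which assumes neither big monodromy nor semisimplicity of Galois representations, and a lower bound for the monodromy of cyclic covers along every subvariety of large dimension.
\end{abstract}

\maketitle

\section{Introduction}

By Faltings \cite{Fal83}, only finitely many curves of a given genus $g\geq 2$ over a number field $K$ have good reduction outside a finite set $S$ of places. The same is conjectured for smooth hypersurfaces of given degree and dimension \cite{JL17}. Two kinds of partial results apply to hypersurfaces in projective spaces of large dimension. The first is sparsity. Ellenberg--Lawrence--Venkatesh \cite{ELV23} showed that the hypersurfaces with good reduction and height at most $B$ fall into $O_\varepsilon(B^\varepsilon)$ classes, and Chiu \cite{Chi22} extended their method to mixed period mappings and Laurent polynomials. The second is non-density. Lawrence--Venkatesh \cite{LV20} showed that the hypersurfaces of degree $d$ in $\PP^m_\QQ$ with good reduction are not Zariski dense, provided that $m$ is large and $d$ is large in terms of $m$.

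A sparse set can be Zariski dense, and non-density lowers the dimension by only one. To go further one has to treat the Zariski closure of the integral points, which is an unknown subvariety with unknown monodromy. In this paper we treat all subvarieties whose dimension exceeds a bound much smaller than the dimension of the parameter space.

\subsection{Divisors with good reduction}

Let $Z$ be a smooth, projective, geometrically connected variety of dimension $m\geq 2$ over $K$, with a very ample line bundle $L$. Fix a smooth projective model $(\mc Z,\mc L)$ over some ring $\mc O_{K,S_0}$. For a finite set $S\supset S_0$, a divisor in $|L^d|(K)$ has \emph{good reduction outside $S$} if its closure in $\mc Z_{\OS}$ is smooth over $\OS$.

Let $\widetilde K$ be the Galois closure of $K$ over $\QQ$. The group $\Gal(\widetilde K(\mu_d)/\widetilde K)\subset(\ZZ/d)^\times$ acts on $\ZZ/d$ by multiplication. Let $\nu_K(d)$ be the least number of orbits on $\ZZ/d$ of a single element of this group. We will see that $\nu_K(d)=2$ for every prime $d$ unramified in $K$, and that $\nu_K(d)=o(d)$ in general. The main theorem is the following.

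\begin{thm}\label{main}
There is a constant $C$, depending only on $(Z_{\overline K},L)$, with the following property. For every $d\geq 2$ and every finite $S\supset S_0$, the Zariski closure in $|L^d|$ of the set of divisors with good reduction outside $S$ has dimension at most
\[
C\,d^m\Big(\frac{\nu_K(d)}{d}\Big)^{\frac{m}{2m+2}}.
\]
\end{thm}

The linear system $|L^d|$ has dimension of order $d^m$. So for fixed $K$ and $\varepsilon>0$, and for all large $d$, integral points are not dense in any subvariety of the discriminant complement of dimension at least $\varepsilon\dim|L^d|$.

Theorem \ref{main} will follow from two statements about algebraic monodromy. Let $X\to Y$ be a smooth projective family over an irreducible complex variety. Let $\mf h\subset\End H^m(X_y,\CC)$ be the Lie algebra of the Zariski closure of the monodromy over the smooth locus of $Y$. It is semisimple, and it is a Hodge substructure \cite[\S4.2]{Del71}. Hence there is a unique $E\in\mf h$ such that $\operatorname{ad}E$ acts on $\mf h^{i,-i}$ by $i$. Write $E_{\mf s}$ for the component of $E$ in a simple factor $\mf s$ of $\mf h$.

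We call $\mf s$ \emph{large} if it is $\mf{sl}_N$, $\mf{so}_N$ or $\mf{sp}_N$ with $N\geq 48$, and we then put $N(\mf s)=N$. The representation $\CC^N$ and its dual are called \emph{natural}. If $h$ is the largest multiplicity of an eigenvalue of $E_{\mf s}$ on $\CC^N$, we define the \emph{width}
\[
w(\mf s):=\min(N-h,\ N/2),
\]
provided that this number is at least $24$. In all other cases, including that of factors which are not large, we put $w(\mf s)=0$. Finally, let $w(Y):=\sum_{\mf s}w(\mf s)$. This does not depend on $y$.

\begin{thm}\label{criterion}
Let $\mc U$ be a smooth quasi-projective $\OS$-scheme. Let $\mc X\to\mc U$ be a smooth projective morphism with a fibrewise action of $\mu_d$. Suppose that every eigenspace of $\mu_d$ in the $m$-th cohomology of a complex fibre has dimension at most $r$. Let $Y\subset\mc U_K$ be a geometrically irreducible closed subvariety of positive dimension. If
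\[
w(Y_\CC)\ \geq\ 48(m+1)\big(\nu_K(d)\,r+3\dim Y\big)
\]
for every embedding $K\to\CC$, then $\mc U(\OS)\cap Y$ is not Zariski dense in $Y$.
\end{thm}

Let $U_d\subset H^0(Z,L^d)$ be the open subvariety of nonzero sections with smooth zero scheme. It carries the family of cyclic covers $X_f=\{t^d=f\}$ of $Z$, formed in the total space of $L$.

\begin{thm}\label{monodromy}
There are constants $C_0,c_0>0$, depending only on $(Z_{\overline K},L)$, with the following property. Let $K\to\CC$ be any embedding, and let $Y\subset U_{d,\CC}$ be an irreducible closed subvariety of dimension $\tau\geq C_0\,d^{\,m-\frac{m}{2m+2}}$. Then the family of cyclic covers over $Y$ satisfies
\[
w(Y)\ \geq\ c_0\,\tau^{2+2/m}\,d^{-m-1}.
\]
\end{thm}

The proof of Theorem \ref{criterion} follows the method of \cite{LV20}. From there we take the $p$-adic period mapping, the use of the Ax--Schanuel theorem of Bakker--Tsimerman \cite{BT19}, and the constraint that purity imposes on subrepresentations. Letting Frobenius permute many local systems in order to shrink its centralizer is also an idea of \cite{LV20}. It was developed by Lawrence--Sawin \cite{LS20} and Kr\"amer--Maculan \cite{KM23}, who obtain finiteness theorems for subvarieties of abelian varieties from big monodromy. The difference here is that the monodromy group is arbitrary and is never determined. We estimate codimensions one Galois orbit of simple factors at a time, and then average over the orbits and over the places above $p$.

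The monodromy of cyclic covers over the whole space $U_d$ was studied by Carlson--Toledo \cite{CT99}. To handle an arbitrary subvariety $Y$ we use only its tangent space at one point. The differential of the period mapping attaches a Kronecker module to each eigenspace. An argument with stable modules, in the sense of King \cite{Kin94}, shows that a certain slope of these modules takes many different values. This forces $\mf h$ to have many different wide factors.

\subsection{Forms with unit discriminant}

We state the case of projective space separately. Let $F_{m,d}(K,S)$ be the Zariski closure of the set of forms of degree $d$ in $m+1$ variables with coefficients in $\OS$ and discriminant in $\OS^\times$. It lies in an affine space of dimension $\binom{d+m}{m}\sim d^m/m!$.

\begin{thm}\label{forms}
Let $m\geq 2$ and $d\geq 3$, and let $S$ be any finite set of places of $K$.
\begin{enumerate}
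\item If $d$ is a prime unramified in $K$, then
\[
\dim F_{m,d}(K,S)=O_m\big(d^{\,m-\frac{m}{2m+2}}\big).
\]
\item For arbitrary $d$,
\[
\dim F_{m,d}(K,S)=O_{m,K}\Big(d^m\Big(\frac{\log\log d}{\log d}\Big)^{\frac m{2m+2}}\Big).
\]
\end{enumerate}
\end{thm}

In \cite[\S1.1]{LV20}, Lawrence and Venkatesh raise the possibility that $F_{m,d}(\QQ,S)$ satisfies a stronger codimension condition than properness. Their theorem was later refined by Baldi--Klingler--Ullmo \cite{BKU23}, who studied the dependence on $S$, and by Ji \cite{Ji24}, who studied the admissible range of $(m,d)$. We know of no earlier bound for $\dim F_{m,d}$ of order smaller than $d^m$ when $m\geq 3$. For $m=2$, Faltings's theorem gives more.

Our results do not prove the conjectured finiteness, which would give $\dim F_{m,d}\leq (m+1)^2$. They also require $d$ to be large compared with the cyclotomic part of $K$. In particular, Theorem \ref{main} says nothing when $K$ contains $\mu_d$.

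\section{Reduction of Theorem \ref{forms} to Theorem \ref{main}}

\begin{lemma}\label{orbits}
If $d$ is a prime unramified in $K$, then $\nu_K(d)=2$. For all $d\geq3$ we have $\nu_K(d)=O_K(d\log\log d/\log d)$.
\end{lemma}

\begin{proof}
In the first case $d$ is unramified in $\widetilde K$ and totally ramified in $\QQ(\mu_d)$. Hence $\Gal(\widetilde K(\mu_d)/\widetilde K)=(\ZZ/d)^\times$, and a primitive root has two orbits.

In general, let $q=O(\log d)$ be the least prime not dividing $d$, and put $e=[\widetilde K:\QQ]$. The index of $\Gal(\widetilde K(\mu_d)/\widetilde K)$ in $(\ZZ/d)^\times$ divides $e$, so this group contains $g=q^e$. Suppose that $j\in\ZZ/d$ has additive order $d'>\sqrt d$ and that its orbit under $g$ has length $l$. Then $d'$ divides $g^l-1$, so $l\geq\log d/(2e\log q)$. Such elements therefore form $O_K(d\log\log d/\log d)$ orbits. The number of remaining elements is at most $\sqrt d$ times the number of divisors of $d$, which is $O(d^{3/4})$.
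\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
A form with unit discriminant defines a divisor in $\PP^m$ with good reduction outside $S$. Passing from divisors to forms raises the dimension by at most one. Now apply Theorem \ref{main} to $(\PP^m,\mc O(1))$ and use Lemma \ref{orbits}.
\end{proof}

\section{Proofs of Theorem \ref{main}, Theorem \ref{criterion} and Theorem \ref{monodromy}}

\subsection{Lemmas on simple Lie algebras}

We work over an algebraically closed field of characteristic zero.

\begin{lemma}\label{roots}
Let $\mf s$ be a large simple Lie algebra, and put $N=N(\mf s)$. Let $E$ and $\Lambda\neq0$ be elements of a Cartan subalgebra with rational eigenvalues. Suppose that $24\leq w\leq N/2$ and that every eigenvalue of $E$ in the natural representation has multiplicity at most $N-w$.
\begin{enumerate}
\item At least $Nw/48$ roots are positive on $E$.
\item If $u$ roots are positive on $\Lambda$, then at least $uw/(48N)$ of them are nonzero on $E$.
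\end{enumerate}
\end{lemma}

\begin{proof}
Let $\epsilon_1,\dots,\epsilon_N$ be the weights of the natural representation. We consider ordered pairs $(i,j)$ with $i\neq j$, and call a pair \emph{special} if $\epsilon_i=-\epsilon_j$. For every pair which is not special, $\epsilon_i-\epsilon_j$ is a root. Every root is such a difference for one or two pairs. We say that $E$ \emph{separates} $(i,j)$ if $\epsilon_i(E)\neq\epsilon_j(E)$, and similarly for $\Lambda$.

The element $E$ separates at least $Nw$ pairs, of which at most $N$ are special. So at least $N(w-1)/4$ roots are positive on $E$. This proves (1).

Let $N-e$ be the largest multiplicity of an eigenvalue of $\Lambda$. Then $\Lambda$ separates at most $2eN$ pairs, so $u\leq eN$. It separates at most $2e$ special pairs. Indeed, special pairs occur only for $\mf{so}_N$ and $\mf{sp}_N$, and there either $0$ is a most frequent eigenvalue or $e\geq N/2$.

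There is a union $I\subset\{1,\dots,N\}$ of level sets of $i\mapsto\epsilon_i(\Lambda)$ with $e/3\leq|I|\leq N/2$. If the largest level set has size at least $N/2$, take its complement. If it has size between $N/3$ and $N/2$, take that set. Otherwise, collect level sets until the total size is between $N/3$ and $2N/3$, and pass to the complement if necessary.

We claim that $E$ separates at least $|I|w/4$ pairs in $I\times I^c$. This is clear if every level set of $E$ misses at least $w/2$ elements of $I^c$. If not, some level set contains more than $|I^c|-w/2\geq N/4$ elements of $I^c$. It misses at least $w$ elements in all, hence at least $w/2$ elements of $I$. This gives at least $Nw/8\geq|I|w/4$ separated pairs.

Counting both orders, at least $ew/6$ pairs are separated by both $E$ and $\Lambda$. At least $ew/6-2e\geq ew/12$ of them are not special. They give at least $ew/24$ roots which are nonzero on both elements, and half of these roots are positive on $\Lambda$. Since $ew/48\geq uw/(48N)$, this proves (2).
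\end{proof}

\begin{lemma}\label{smallreps}
There is an absolute constant $C_1$ with the following property. Let $W$ be an irreducible representation of a simple Lie algebra $\mf s$, with highest weight vector $g$. If $\dim\mf s g>C_1(\dim W)^{2/3}$, then $\mf s$ is large and $W$ is natural.
\end{lemma}

\begin{proof}
Only finitely many simple Lie algebras are not large, and we exclude them by taking $C_1$ large. Let $\mf s$ be large of rank $\ell$. If $\dim W>\ell^3/8$, then $\dim\mf sg\leq\dim\mf s\leq3\ell^2\leq12(\dim W)^{2/3}$.

By \cite[Theorem 5.1]{Lub01}, applied in large characteristic, a nontrivial irreducible representation of dimension at most $\ell^3/8$ is natural or is the nontrivial constituent of $\Lambda^2V$, $\operatorname{Sym}^2V$ or, in type $A$, of $V\otimes V^*$. Here $V$ is natural. In the last three cases $g$ is a product of two vectors. Hence $\dim\mf sg\leq2N(\mf s)$, while $\dim W\geq N(\mf s)^2/3$.
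\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

We may enlarge $S$ so that $d$ is invertible in $\OS$. Suppose that $\mc U(\OS)\cap Y$ is dense in $Y$. Let $Y'\to Y$ be a projective resolution of singularities over $K$, and let $X\to Y'$ be the induced family. The integral points in the locus where $Y'\to Y$ is an isomorphism form a dense set $\Sigma\subset Y'(K)$.

By the Chebotarev density theorem we can choose an odd prime $p$, not below any place of $S$, such that $p$ splits completely in $K$ and multiplication by $p$ has $\nu_K(d)$ orbits on $\ZZ/d$. The letter $v$ will run over the embeddings $K\to\QQ_p$. We fix an isomorphism $\Qb\simeq\CC$, so that each $v$ also gives an embedding $K\to\CC$.

\subsubsection*{Realizations of the monodromy Lie algebra}

Let $\overline X_k$ be a smooth projective compactification over $K$ of the $k$-fold fibre power of $X\to Y'$. In Betti, de Rham or $p$-adic \'etale cohomology, let $I_k(y)$ be the image of
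\[
H^{km}(\overline X_k)\longrightarrow H^{km}(X_y^k)\longrightarrow H^m(X_y)^{\otimes k}.
\]
Let $\mf h(y)\subset\End H^m(X_y)$ be the Lie algebra annihilating all the $I_k(y)$.

In Betti cohomology, $I_k(y)$ is the space of monodromy invariants \cite[4.1.1]{Del71}. The Zariski closure of the monodromy is reductive and preserves a nondegenerate bilinear form, so it is the fixer of these invariants. Thus the Betti realization of $\mf h(y)$ is the Lie algebra $\mf h$ of the introduction. By comparison with Betti cohomology, the de Rham realizations form a horizontal subbundle over $Y'$. For $y\in\Sigma$, let $\mf g_y$ be the \'etale realization tensored with $\Qb$. It is a semisimple Lie algebra on which $G_K=\Gal(\overline K/K)$ acts by automorphisms.

For $y\in\Sigma$, the representation $H^m_{\text{\'et}}(X_{y,\overline K},\Qb)$ is crystalline at each $v$. Let $\DD_v$ be Fontaine's crystalline functor at $v$. Since $K_v=\QQ_p$, it takes values in filtered $\Qb$-vector spaces with a linear automorphism $\varphi$, and it agrees with the de Rham functor. The $p$-adic comparison isomorphism \cite{Fal89} is functorial and compatible with products. Therefore
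\[
\DD_v(\mf g_y)=\mf h_{\mathrm{dR}}(y)\otimes_{K,v}\Qb .
\]
On the tensor category generated by $H^m_{\text{\'et}}(X_{y,\overline K},\Qb)$, the functor $\DD_v$ is a fibre functor over an algebraically closed field, so it is isomorphic to the forgetful functor. In particular, there is an isomorphism of Lie algebras $\mf g_y\simeq\DD_v(\mf g_y)$ which takes every $G_K$-subrepresentation $W$ to $\DD_v(W)$. Thus $\DD_v$ preserves ideals, parabolic subalgebras and nilradicals, together with their types.

\subsubsection*{The period mappings}

For each $v$, the points of $Y'(K_v)$ lying over $\mc U(\ZZ_p)$ form a compact set. Cover it by finitely many small closed polydiscs. After replacing $\Sigma$ by a dense subset, we may assume that for each $v$ it lies in one such polydisc $B_v$. We take $B_v$ so small that it lies in an affine open subset of $Y'$, maps into a residue disc of $\mc U$, and trivializes the Gauss--Manin connection.

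Fix $y_0\in\Sigma$ and put $\mf h_v=\DD_v(\mf g_{y_0})$. Parallel transport identifies $\DD_v(\mf g_y)$ with $\mf h_v$ for every $y\in\Sigma$. It commutes with $\varphi$, because it is induced by the identification of both de Rham cohomologies with the crystalline cohomology of the common special fibre; see \cite[\S3]{LV20}.

For an ideal $\mf b\subset\mf h_v$, let $\mc F(\mf b)$ be the orbit of the Hodge filtration of $\mf b$ at $y_0$ under the adjoint group. It is a flag variety, and it is the product of the $\mc F(\mf s)$ over the simple factors $\mf s$ of $\mf b$. The Hodge filtration gives an analytic mapping
\[
\Phi_v\colon B_v\longrightarrow\mc F(\mf h_v).
\]
Its image does lie in $\mc F(\mf h_v)$, because its Taylor series at $y_0$ is defined over $K$ and is also the Taylor series of the complex period mapping. The next lemma is the argument of \cite[Lemma 9.3]{LV20}, which we repeat for an arbitrary monodromy group.

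\begin{lemma}\label{AS}
Let $O\subset\mc F(\mf h_v)$ be a closed subset of codimension at least $\dim Y$. Then $\{y\in\Sigma:\Phi_v(y)\in O\}$ is not Zariski dense in $Y'$.
\end{lemma}

\begin{proof}
We use the following consequence of \cite[Theorem 1.1]{BT19}. Let $O$ be a closed subset of the orbit of the Hodge filtration under the connected algebraic monodromy group, of codimension at least the dimension of the base. Then every positive-dimensional component of its preimage under a local complex period mapping lies in a proper algebraic subvariety of the base.

Suppose that the set in the lemma is dense. Let $O$ be defined over a finite extension $K'$ of $\QQ_p$. The closed analytic subset $\Phi_v^{-1}(O)$ of the affinoid $B_{v,K'}$ has finitely many irreducible components. So one of them, say $A$, contains a subset of $\Sigma$ which is dense in $Y'$. Choose $y\in A\cap\Sigma$ and use it as the base point for parallel transport.

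Let $Y''\subset Y'$ be an affine open subset containing $B_v$. Let $I\subset\widehat{\mc O}_{Y'_{K'},y}=K'[[t_1,\dots,t_n]]$ be the ideal of the formal preimage of $O$. The maps $\mc O(Y''_{K'})\to\mc O(A)\to\widehat{\mc O}_{A,y}$ are injective, the first by density and the second by Krull's theorem. Hence $I$ contains no nonzero regular function on $Y''_{K'}$. This remains true after extending scalars to $\CC$, as one sees by applying $K'$-linear forms $\CC\to K'$ to the coefficients of a relation.

Now $I\,\CC[[t_1,\dots,t_n]]$ is also the ideal of the formal preimage of $O$ under the complex period mapping. So the germ at $y$ of the complex preimage of $O$ is Zariski dense. One of its components is then Zariski dense, hence of positive dimension. This contradicts the statement recalled above.
\end{proof}

\subsubsection*{Frobenius cycles}

The automorphism $\varphi$ permutes the simple factors of $\mf h_v$. We call its orbits \emph{cycles}. The number $N(\mf s)$ is constant on each cycle of large factors.

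\begin{lemma}\label{cycles}
The sum of $N(\mf s)$ over a set of representatives of the cycles of large factors is at most $\nu_K(d)\,r$.
\end{lemma}

\begin{proof}
The action of the group scheme $\mu_d$ gives a decomposition
\[
H^m_{\mathrm{dR}}(X_{y_0})\otimes_{K,v}\QQ_p=\bigoplus_{j\in\ZZ/d}V_j,
\]
where $\zeta\in\mu_d$ acts on $V_j$ by $\zeta^j$. Over $\QQ_p(\mu_d)$, the semilinear crystalline Frobenius commutes with the action of each $\zeta$. Hence $\varphi(V_j)=V_{pj}$.

Extend scalars to $\Qb$. The algebra $\mf h_v$ preserves each $V_j$, since monodromy commutes with $\mu_d$. Every simple factor acts nontrivially on some $V_j$. So if we fix representatives $j$ for the $\nu_K(d)$ orbits of $p$, every cycle has a member which acts nontrivially on one of these $V_j$.

A nontrivial representation of a large $\mf s$ has dimension at least $N(\mf s)$, and an irreducible representation of $\mf h_v$ is a tensor product over the simple factors. Hence the sum of $N(\mf s)$ over the large factors acting nontrivially on $V_j$ is at most $\dim V_j\leq r$.
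\end{proof}

\subsubsection*{The codimension estimate}

A \emph{block} of $y\in\Sigma$ is an ideal $\mf a\subset\mf g_y$ which is the sum of one $G_K$-orbit of large simple factors. Let $N$ be the common value of $N(\mf s)$ on these factors, and let $c_v$ be the number of cycles in $\DD_v(\mf a)$. Put
\[
\delta_v(\mf a):=\frac1{48(m+1)}\sum_{\mf s\subset\DD_v(\mf a)}w(\mf s)\ -\ Nc_v.
\]
The ideals $\DD_v(\mf a)$ partition the large factors of $\mf h_v$. By Lemma \ref{cycles} and the hypothesis of the theorem,
\begin{equation}\label{total}
\sum_{\mf a}\delta_v(\mf a)\geq3\dim Y\qquad\text{for every }v\text{ and every }y\in\Sigma .
\end{equation}
We call a block \emph{irreducible} if it has no proper $G_K$-stable parabolic subalgebra.

\begin{lemma}\label{finite}
As $y$ varies in $\Sigma$, the irreducible blocks fall into finitely many isomorphism classes of Lie algebras with $G_K$-action.
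\end{lemma}

\begin{proof}
Let $\mf a$ be an irreducible block. The Zariski closure of the image of $G_K$ in $G=\Aut(\mf a)$ is reductive. Otherwise the theorem of Borel--Tits \cite[\S3]{BoT71} would attach to its unipotent radical a canonical proper parabolic subalgebra, and this would be $G_K$-stable. So $\mf a$ is a semisimple representation.

By Faltings's finiteness lemma \cite[Lemma 2.3]{LV20}, there are only finitely many semisimple $\QQ_p$-representations of $G_K$ of given dimension which are unramified outside a given finite set, are pure of given weight, and have Frobenius polynomials with integer coefficients. Hence $H^m_{\text{\'et}}(X_{y,\overline K},\QQ_p)$ has only finitely many possible semisimplifications. It follows that there are finitely many possibilities for $\mf a$ as a linear representation. There are also finitely many possibilities for $\mf a$ as a Lie algebra.

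It remains to show that the homomorphisms $G_K\to G$ in one $\GL(\mf a)$-conjugacy class form finitely many $G$-conjugacy classes. They all factor through one compact $p$-adic Lie group, which is topologically finitely generated. So they are determined by tuples $x\in G^s$ lying in a single $\GL(\mf a)$-orbit $\Omega$.

We conclude by Richardson's argument \cite{Ric67}. Since $G$ is reductive, $\Lie G$ has a $G$-stable complement in $\End(\mf a)$. A tangent vector to $\Omega$ at $x$ has the form $((\operatorname{Ad}x_i-1)\eta)_i$. If it is also tangent to $G^s$, we may replace $\eta$ by its projection to $\Lie G$. Thus every $G$-orbit is open in $\Omega\cap G^s$, and there are only finitely many orbits.
\end{proof}

\begin{lemma}\label{estimate}
For every $y\in\Sigma$, every block $\mf a$ of $y$ and every $v$, there is a closed subset $O_v(\mf a)\subset\mc F(\DD_v(\mf a))$ containing the projection of $\Phi_v(y)$, such that
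\[
\sum_v\codim O_v(\mf a)\ \geq\ \frac13\sum_v\delta_v(\mf a).
\]
These subsets can be chosen from a finite collection which does not depend on $y$.
\end{lemma}

\begin{proof}
Write $\mf b_v=\DD_v(\mf a)$. This is one of the finitely many ideals of $\mf h_v$. Let $F_v$ be its Hodge filtration at $y$. Codimensions are nonnegative, so it is enough to prove the inequality with $1/3$ replaced by some factor which is at least $1/3$.

\emph{Case 1: $\mf a$ is irreducible.} The filtrations $F$ for which $(\mf b_v,\varphi,F)$ is isomorphic to $\DD_v(\mf a)$ form one orbit of the centralizer of $\varphi$ in $\Aut(\mf b_v)$. Let $O_v(\mf a)$ be the closure of the intersection of this orbit with $\mc F(\mf b_v)$. By Lemma \ref{finite}, only finitely many such sets occur.

The Lie algebra of the centralizer is $\mf b_v^{\varphi}$. An element fixed by $\varphi$ is determined by its components in one factor from each cycle. Hence $\dim O_v(\mf a)\leq c_vN^2$. By Lemma \ref{roots}(1), $\dim\mc F(\mf s)\geq Nw(\mf s)/48$ for each factor $\mf s$ of $\mf b_v$. Therefore $\codim O_v(\mf a)\geq N\delta_v(\mf a)$.

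\emph{Case 2: $\mf a$ has a proper $G_K$-stable parabolic subalgebra.} Let $\mf u$ be its nilradical. Since $G_K$ permutes the factors of $\mf a$ transitively, $\mf u$ meets each of them in a subspace of the same dimension $u$. The nilradical of a proper parabolic subalgebra of a simple Lie algebra has dimension at least the rank, so $u\geq N/3$. Put
\[
\mf u_v=\DD_v(\mf u),\qquad k_v=\dim(\mf u_v\cap F_v^1).
\]

Let $\mc P_v$ be the projective variety of $\varphi$-stable parabolic subalgebras $\mf p\subset\mf b_v$ whose nilradical $\mf n(\mf p)$ meets each simple factor in dimension $u$. Such a $\mf p$ is determined by its components in one factor from each cycle, so $\dim\mc P_v\leq c_vu$. Define
\[
O_v(\mf a)=\{F\in\mc F(\mf b_v):\ \dim(\mf n(\mf p)\cap F^1)\geq k_v\text{ for some }\mf p\in\mc P_v\}.
\]
This set is closed, contains $F_v$, and depends only on $\mf b_v$, $u$ and $k_v$.

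For fixed $\mf p$, the corresponding parabolic subgroup has finitely many orbits on $\mc F(\mf b_v)$. The orbit of $F$ has codimension $\dim\mf b_v/(\mf p+F^0)$. By duality under the Killing form, this equals $\dim(\mf n(\mf p)\cap F^1)$. Hence
\begin{equation}\label{schubert}
\codim O_v(\mf a)\geq k_v-c_vu.
\end{equation}

To bound $k_v$, put
\[
t_v=\sum_i i\dim\gr^i_{F_v}\mf u_v,\qquad n_v=\sum_{i\neq0}\dim\gr^i_{F_v}\mf u_v.
\]
Only integers $i\leq m$ occur, so $t_v+n_v\leq(m+1)k_v$. Any two parabolic subalgebras contain a common Cartan subalgebra. Choose one contained in $F_v^0$ and in the normalizer of $\mf u_v$. It contains a conjugate of $E$ which splits $F_v$, and an element $\Lambda$ whose positive roots are those of $\mf u_v$. Applying Lemma \ref{roots}(2) to each factor of positive width gives
\[
n_v\geq\frac u{48N}\sum_{\mf s\subset\mf b_v}w(\mf s).
\]
Together with \eqref{schubert}, this yields
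\[
\codim O_v(\mf a)\ \geq\ \frac uN\,\delta_v(\mf a)+\frac{t_v}{m+1}.
\]

It remains to check that $\sum_vt_v=0$. The representation $\mf u\subset\End H^m_{\text{\'et}}(X_{y,\overline K},\Qb)$ is pure of weight zero. The character $\det\operatorname{Ind}_K^\QQ\mf u$ of $G_\QQ$ is crystalline at $p$, so it is a power of the cyclotomic character times a character of finite order. By purity it has finite order. Since $p$ splits completely in $K$, the filtration attached to this character at $p$ jumps at $\sum_vt_v$. Hence $\sum_vt_v=0$.
\end{proof}

We can now finish the proof. For $y\in\Sigma$, let $O_v(y)\subset\mc F(\mf h_v)$ be the product of the sets $O_v(\mf a)$ over the blocks of $y$ and of the varieties $\mc F(\mf s)$ over the factors which are not large. By Lemma \ref{estimate} and \eqref{total},
\[
\sum_v\codim O_v(y)\ \geq\ \frac13\sum_v\sum_{\mf a}\delta_v(\mf a)\ \geq\ [K:\QQ]\dim Y.
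\]
So for each $y\in\Sigma$ there is a $v$ such that $O_v(y)$, which contains $\Phi_v(y)$, has codimension at least $\dim Y$. Only finitely many pairs $(v,O_v(y))$ occur. By Lemma \ref{AS}, $\Sigma$ is a finite union of sets which are not dense. This contradiction proves Theorem \ref{criterion}. \qed

\subsection{Kronecker modules}

Let $T$ be a finite-dimensional complex vector space. A \emph{$T$-module} is a pair $\mathsf M=(M,M')$ of finite-dimensional vector spaces with a bilinear map $T\times M\to M'$. These form an abelian category. For a subspace $A\subset M$, let $TA\subset M'$ be the span of all products. If $M\neq0$, define
\[
\varepsilon(\mathsf M):=\min_{0\neq A\subset M}\frac{\dim TA}{\dim A}.
\]
For a real number $\varepsilon$, put $\deg_\varepsilon(M,M')=\dim M'-\varepsilon\dim M$. This is additive in exact sequences. We have $\varepsilon(\mathsf M)\geq\varepsilon$ if and only if every submodule of $\mathsf M$ has $\deg_\varepsilon\geq0$. A submodule of a direct sum is an extension of submodules of the summands, so
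\begin{equation}\label{sum}
\varepsilon(\mathsf M_1\oplus\mathsf M_2)=\min\big(\varepsilon(\mathsf M_1),\varepsilon(\mathsf M_2)\big).
\end{equation}

\begin{lemma}\label{schur}
Let $\mathsf M_1=(M_1,M_1')$ and $\mathsf M_2=(M_2,M_2')$ be $T$-modules with $M_1,M_2\neq0$. Let $R$ be a space of morphisms $\mathsf M_1\to\mathsf M_2$ whose nonzero elements are injective on $M_1$. Suppose that $\dim Tg\geq b$ for every nonzero $g\in M_1$, and that $b\dim R>\dim M_2'$. Then $\varepsilon(\mathsf M_2)<\varepsilon(\mathsf M_1)$.
\end{lemma}

\begin{proof}
Put $\varepsilon=\varepsilon(\mathsf M_1)$ and $\deg=\deg_\varepsilon$, and suppose that $\varepsilon(\mathsf M_2)\geq\varepsilon$. Let $A\subset M_1$ be a nonzero subspace of least dimension with $\dim TA=\varepsilon\dim A$, and let $\mathsf A=(A,TA)$. Every submodule of $\mathsf A$ has nonnegative degree, and only $0$ and $\mathsf A$ have degree zero.

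The kernel and the image of an endomorphism of $\mathsf A$ have nonnegative degrees whose sum is zero. So both have degree zero, and the endomorphism is zero or invertible. Hence $\End(\mathsf A)=\CC$.

The evaluation morphism $\mathsf A\otimes R\to\mathsf M_2$ has a nonzero kernel, because $\dim TA\cdot\dim R>\dim M_2'$. Its kernel and image again have nonnegative degrees whose sum is zero, so the kernel has degree zero. Let $\mathsf B$ be a minimal nonzero submodule of degree zero of the kernel.

Choose a basis of $R$. Each coordinate projection $\mathsf B\to\mathsf A$ has kernel and image of degree zero, so it is zero or an isomorphism. Since $\End(\mathsf A)=\CC$, it follows that $\mathsf B=\mathsf A\otimes h$ for some nonzero $h\in R$. Then $hA=0$, which contradicts the injectivity of $h$.
\end{proof}

\subsection{Proof of Theorem \ref{monodromy}}

We work over $\CC$. Let $\omega_Z$ and $\Theta_Z$ be the canonical and tangent bundles of $Z$. Put
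\[
R_j=H^0(Z,L^j),\qquad M_j=H^0(Z,\omega_Z\otimes L^j).
\]
Since $L$ is very ample, $\dim R_j\geq\binom{j+m}m$.

\subsubsection*{The eigenspaces}

Fix a smooth point $f$ of $Y$, with zero divisor $D\subset Z$. The direct image on $Z$ of $\Omega^i_{X_f}$ is
\[
\Omega_Z^i\ \oplus\ \bigoplus_{j=1}^{d-1}\Omega^i_Z(\log D)\otimes L^{j-d},
\]
and the summands are the eigensheaves of $\mu_d$ \cite[\S3]{EV92}. Let $V_0=H^m(Z,\CC),V_1,\dots,V_{d-1}$ be the corresponding eigenspaces in $H^m(X_f,\CC)$.

For $j\neq0$, the space $V_j$ is the $m$-th cohomology of a rank one local system on the affine variety $Z\setminus D$, with nontrivial monodromy around $D$. The cohomology of this local system agrees with its compactly supported cohomology, so it vanishes outside degree $m$. Thus $\dim V_j=|\chi(Z\setminus D)|$. By the adjunction formula, $\chi(Z\setminus D)$ is a polynomial in $d$ of degree at most $m$.

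We may therefore fix $\gamma\geq1$ such that $\dim V_j\leq\gamma d^m$ for all $d$ and $j$, such that
\[
\dim R_j\leq\gamma j^m,\qquad \dim M_j+h^0(\Theta_Z\otimes\omega_Z\otimes L^j)\leq\gamma j^m\qquad(j\geq1),
\]
and such that $\dim M_j\geq j^m/\gamma$ for $j\geq\gamma$. The same $\gamma$ works for all embeddings of $K$. Put $r=\gamma d^m$, so that $\tau\leq r$.

Below, implied constants depend only on $m$ and $\gamma$, and $C_0$ is taken large in terms of them. Since $m\geq2$, the hypothesis on $\tau$ gives
\begin{equation}\label{taubig}
\tau\geq C_0\,d^{5m/6}.
\end{equation}

For $1\leq j<d$, the first two Hodge pieces of $V_j$ are
\[
V_j^{m,0}=M_j,\qquad V_j^{m-1,1}=M_j':=H^1\big(Z,\Theta_Z(-\log D)\otimes\omega_Z\otimes L^j\big).
\]
Twist the exact sequence
\[
0\to\Theta_Z(-\log D)\to\Theta_Z\to L^d|_D\to0
\]
by $\omega_Z\otimes L^j$. Let $\partial_j\colon M_{j+d}\to M_j'$ be restriction to $D$ followed by the connecting homomorphism. The restriction has kernel $fM_j$, so $\dim\ker\partial_j\leq\gamma j^m$.

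Let $T_0\subset R_d$ be the tangent space of $Y$ at $f$. The period mapping of $Y$ takes values in an orbit of the algebraic monodromy group. By Griffiths transversality, its differential is therefore a linear map $\theta\colon T_0\to\mf h^{-1,1}$. The operator $\theta(\xi)$ is cup product with the Kodaira--Spencer class of $\xi$. This class lies in $H^1(X_f,\Theta_{X_f})^{\mu_d}=H^1(Z,\Theta_Z(-\log D))$, where it is, up to sign, the image of $\xi|_D$ under the connecting homomorphism. Hence, up to a nonzero scalar,
\begin{equation}\label{ivhs}
\theta(\xi)g=\partial_j(\xi g)\qquad(\xi\in T_0,\ g\in M_j).
\end{equation}

Put $J=\lfloor(\tau/4\gamma)^{1/m}\rfloor$. Then $2\gamma\leq J<d$. Multiplication by a nonzero $g$ is injective on $R_d$. So for every subspace $T\subset T_0$ we obtain
\begin{equation}\label{inj}
\dim\theta(T)g\geq\dim T-\tau/4\qquad(0\neq g\in M_j,\ 1\leq j\leq J).
\end{equation}

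\subsubsection*{The constituents meeting $M_j$}

The algebra $\mf h$ preserves each $V_j$. The Hodge grading operator minus $E$ is semisimple and commutes with $\mf h$. So we can fix a decomposition of each $V_j$ into irreducible $\mf h$-modules $W$, on each of which the Hodge grading is given by $E$ up to a shift. We call such a summand $W\subset V_j$ \emph{leading} if $1\leq j\leq J$ and $W\cap M_j\neq0$. In that case $W\cap M_j$ is the eigenspace $W^\tp$ for the largest eigenvalue of $E$ on $W$.

\begin{lemma}\label{leading}
Every leading summand has the form $W=W_{\mf s}\otimes W'$. Here $W_{\mf s}$ is a natural representation of a large factor $\mf s$ with $N(\mf s)\geq\tau/2m$, and $W'$ is a representation of the sum of the other factors.
\end{lemma}

\begin{proof}
Write $W=\bigotimes_{\mf s}W_{\mf s}$. Choose a Borel subalgebra of $\mf h$ containing $E$ and contained in $F^0\mf h$. A highest weight vector $g=\bigotimes g_{\mf s}$ then lies in $W^\tp$. By \eqref{inj}, $\dim\mf h^{-1,1}g\geq3\tau/4$.

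A factor $\mf s$ with $\mf s^{-1,1}g_{\mf s}\neq0$ contributes at least $1$ to the difference between the largest and the smallest eigenvalue of $E$ on $W$. This difference is at most $m$, so there are at most $m$ such factors. Hence one of them has $\dim\mf sg_{\mf s}\geq\tau/2m$. By \eqref{taubig},
\[
\tau/2m>C_1r^{2/3}\geq C_1(\dim W_{\mf s})^{2/3}.
\]
By Lemma \ref{smallreps}, $\mf s$ is large and $W_{\mf s}$ is natural. Finally, $N(\mf s)\geq\dim\mf sg_{\mf s}\geq\tau/2m$.
\end{proof}

Fix such a factorization for each leading $W$. On $W$ we have
\[
\theta(\xi)=\theta_{\mf s}(\xi)\otimes1+1\otimes\theta'_W(\xi),
\]
where $\theta_{\mf s}$ is the component of $\theta$ in $\mf s$ and $\theta'_W(\xi)\in\End(W')$. Let $T\subset T_0$ be the common kernel of the maps $\theta'_W$.

For each $j$, the sum of $\dim W'$ over the leading summands of $V_j$ is at most $2mr/\tau$. So the codimension of $T$ in $T_0$ is at most
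\[
J(2mr/\tau)^2=O\big(d^{2m}\tau^{-3/2}\big).
\]
By \eqref{taubig} we have $\tau^{5/2}\geq C_0^{5/2}d^{2m}$, so this codimension is at most $\tau/4$. Regard $\mathsf M_j=(M_j,M_j')$ as a $T$-module by $(\xi,g)\mapsto\partial_j(\xi g)$. By \eqref{ivhs} and \eqref{inj},
\begin{equation}\label{half}
\dim Tg\geq\tau/2\qquad(0\neq g\in M_j,\ 1\leq j\leq J).
\end{equation}

\subsubsection*{Many different slopes}

For $J/2\leq j\leq J$, put $\varepsilon_j=\varepsilon(\mathsf M_j)$. In this range $\dim M_j\gg\tau$, so
\begin{equation}\label{slopebound}
\varepsilon_j\leq\frac r{\dim M_j}\ll\frac{d^m}\tau .
\end{equation}
Let $k=\lceil(2\,m!\,r/\tau)^{1/m}\rceil$. Then $k\ll d\,\tau^{-1/m}$ and $(\tau/2)\dim R_k>r$.

Connecting homomorphisms commute with multiplication by sections. So whenever $J/2\leq j\leq J-k$, the space $R_k$ is a space of morphisms $\mathsf M_j\to\mathsf M_{j+k}$, and its nonzero elements are injective on $M_j$. By \eqref{half} and Lemma \ref{schur},
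\[
\varepsilon_{j+k}<\varepsilon_j .
\]
Let $\mc J$ be the set of integers in $[J/2,J]$ which are congruent to $J$ modulo $k$. The numbers $\varepsilon_j$ with $j\in\mc J$ are pairwise distinct, and
\begin{equation}\label{many}
|\mc J|\geq\frac J{2k}\gg\frac{\tau^{2/m}}d .
\end{equation}

\subsubsection*{From slopes to simple factors}

To a natural representation $W_{\mf s}$ of a large factor $\mf s$, attach the $T$-module
\[
\mathsf N(W_{\mf s})=\big(W_{\mf s}^\tp,\ \theta_{\mf s}(T)W_{\mf s}^\tp\big).
\]
It depends only on $\mf s$ and on the choice between $\CC^N$ and its dual. By the definition of $T$, the module $(M_j,TM_j)$ is the direct sum of the modules $\mathsf N(W_{\mf s})\otimes (W')^\tp$ over the leading summands of $V_j$.

By \eqref{sum}, for each $j\in\mc J$ there is a leading summand $W_{\mf s_j}\otimes W'$ of $V_j$ with
\[
\varepsilon\big(\mathsf N(W_{\mf s_j})\big)=\varepsilon_j .
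\]
Since the $\varepsilon_j$ are distinct, a given factor occurs as $\mf s_j$ for at most two values of $j\in\mc J$.

Fix $j\in\mc J$, and choose a nonzero subspace $A\subset W_{\mf s_j}^\tp$ with $\dim TA=\varepsilon_j\dim A$. Tensoring with a nonzero vector of $(W')^\tp$ embeds $(A,TA)$ in $\mathsf M_j$. So \eqref{half} and \eqref{slopebound} give
\[
\dim TA\geq\frac\tau2\gg\frac{\tau^2}{d^m},\qquad \dim A\geq\frac\tau{2\varepsilon_j}\gg\frac{\tau^2}{d^m}.
\]
By \eqref{taubig}, both dimensions are at least $24$. The spaces $A$ and $TA$ lie in different eigenspaces of $E_{\mf s_j}$ on $W_{\mf s_j}$. Hence
\[
w(\mf s_j)\geq\min(\dim A,\dim TA)\gg\tau^2/d^m .
\]
Summing over the distinct factors $\mf s_j$ and using \eqref{many}, we obtain $w(Y)\gg\tau^{2+2/m}d^{-m-1}$. This proves Theorem \ref{monodromy}. \qed

\subsection{Proof of Theorem \ref{main}}

Enlarging $S$ only enlarges the set of divisors with good reduction. So we may assume that $d$ is invertible in $\OS$, that $\OS$ is a principal ideal domain, and that $H^0(\mc Z_{\OS},\mc L^d)$ is free and commutes with base change. In the corresponding affine space over $\OS$, let $\mc U$ be the open subscheme of nonzero sections with smooth zero scheme. The cyclic covers form a smooth projective family over $\mc U$ with an action of $\mu_d$, and their eigenspaces have dimension at most $r=\gamma d^m$.

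A divisor with good reduction outside $S$ has a primitive equation, and this equation is a point of $\mc U(\OS)$. It is therefore enough to bound the dimension $\tau$ of an irreducible component $Y$ of the Zariski closure of $\mc U(\OS)$ in $U_d$. Integral points are dense in $Y$, so $Y$ is geometrically irreducible.

Suppose that $\tau>C\,d^m(\nu_K(d)/d)^{m/(2m+2)}$ with $C\geq C_0$. Since $\nu_K(d)\geq1$, Theorem \ref{monodromy} applies for every embedding $K\to\CC$, and gives
\[
w(Y_\CC)\ \geq\ c_0\,C^{2+2/m}\,\nu_K(d)\,d^m .
\]
On the other hand, $\nu_K(d)r+3\tau\leq4\gamma\,\nu_K(d)\,d^m$. If we choose $C$ so that $c_0C^{2+2/m}\geq192(m+1)\gamma$, then Theorem \ref{criterion} shows that integral points are not dense in $Y$. This contradiction proves Theorem \ref{main}. \qed

\end{document}
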